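\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\calH{\mathcal{H}}
\def\calK{\mathcal{K}}
\def\sE{\mathsf{E}}
\def\sF{\mathsf{F}}
\def\bp{\mathbf{p}}
\def\bq{\mathbf{q}}
\def\hot{\mathbin{\widehat{\otimes}}}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Ins}{Ins}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

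\begin{document}

\title{Theta Correspondence for Real Unitary Groups via Translation Functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the theta correspondence for every real dual pair $U(p,q)\times U(r,s)$ and every irreducible representation. A finite combinatorial rule decides whether the theta lift is non-zero and computes its Langlands parameter. This extends the results of Paul in almost equal rank, and those of Atobe and Ichino for tempered representations. The main tool is that theta lifting commutes with all but two of the elementary translation functors.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Ho}, Howe proved that the Weil representation matches certain irreducible representations of one member of a real reductive dual pair bijectively with certain irreducible representations of the other. It has been a basic problem ever since to say, in terms of the local Langlands correspondence, which representations take part and what is matched with what. For $p$-adic unitary groups the problem was solved in three stages: by Gan--Ichino \cite{GI} in almost equal rank, by Atobe--Gan \cite{AG} for tempered representations, and by Baki\'c--Hanzer \cite{BH} in general. Chen--Zou \cite{CZ1} used the first of these descriptions as a construction of the local Langlands correspondence for non quasi-split unitary groups. The answer is also known for complex groups and for pairs of general linear groups \cite{AB,Mo,Mi}.\\

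For real unitary groups, however, the third stage has been missing. The correspondence is known when one group is compact \cite{KV}, when the two dimensions differ by at most one (Paul \cite{P1,P2}), and for one-dimensional representations (Paul--Trapa \cite{PT}). J.-S. Li \cite{Li} treated sufficiently regular discrete series. For tempered representations, Atobe \cite{At} decided when the lift is non-zero and Ichino \cite{Ic} computed it. As far as we know, neither question has been answered for a general non-tempered representation. Such representations occur at the real places of automorphic forms, for instance in the global theory of \cite{CZ2}.\\

The goal of this paper is to answer both questions for all irreducible representations and all signatures (Theorem \ref{MainTheorem}). If the dimensions differ by $l\geq0$, then lifting adds to the infinitesimal character a string $S$ of $l$ consecutive numbers. The part of the Langlands parameter which is not contained in $S$ is carried over to the lift, with some signs reversed. The part contained in $S$ is inserted into the parameter of the trivial representation of a unitary group in $l$ variables, by a procedure similar to Schensted insertion. Apart from an evident condition on signatures, the lift vanishes exactly when this procedure fails.\\

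The proof rests on one observation. The Heisenberg algebra gives maps in both directions between the Weil representation tensored with the standard representation of one group, and the Weil representation tensored with the dual standard representation of the other. Their composites are Casimir operators. It follows that theta lifting commutes with moving an entry of the infinitesimal character by one unit, unless the entry leaves $S$ (Proposition \ref{Commute}). We can therefore move entries far away, where parabolic induction and Li's theorem apply, and then bring them back.\\

Several ideas come from earlier work. Translation functors play the role that Jacquet functors play in the $p$-adic arguments of M\'{\i}nguez \cite{Mi} and Gan--Takeda \cite{GT}. For another comparison of these two kinds of functors, see \cite{DHXZ}. Translating a cohomologically induced module out of the good range is the method of Trapa \cite{Tr}, and the elementary moves of our procedure are Vogan's wall-crossing operators \cite{V1}, made explicit for $U(p,q)$ by Garfinkle \cite{Ga}. Proposition \ref{Kudla} sharpens the induction principle of \cite{Ku,Mo,AB,P1}. We do not treat orthogonal-symplectic or quaternionic pairs.\\

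The paper is organized as follows. Section 2 describes the parameters and states the main theorem. Section 3 lists the known facts on theta lifts that we use. Sections 4 and 5 study the behavior of theta lifts under translation and under parabolic induction. Section 6 combines the two.

\section*{Notation}
Apart from the Weil representation, all representations are Casselman--Wallach representations (smooth, Fr\'echet, of moderate growth and of finite length), and all maps are continuous. We write $X^\vee$ for the contragredient of $X$. A constituent is an irreducible subquotient. We call $X$ \emph{$\pi$-isotypic} if $X\neq0$ and all its constituents are isomorphic to $\pi$. If $\chi$ is a character of $\CC^\times$ and $Y$ is a representation of $U(p-1,q-1)$, then $\chi\rtimes Y$ is the representation of $U(p,q)$ obtained by normalized induction from the stabilizer of an isotropic line. The symbol $|z|$ denotes the usual absolute value.

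\section{Local Langlands Correspondence}

\subsection{Hermitian and skew-Hermitian spaces}
Let $W$ be a complex skew-Hermitian space of signature $(p,q)$ and dimension $n$. Let $V$ be a Hermitian space of signature $(r,s)$ and dimension $m$. Put $G=U(W)$ and $G'=U(V)$. The theta correspondence is symmetric in the two groups, so we assume that $l=m-n\geq0$. Put
\[
t=\frac{l-1}{2},\qquad \Lambda=t+\ZZ,\qquad S=\{-t,-t+1,\dots,t\}.
\]
The set $S$ has $l$ elements. In particular it is empty if $l=0$.

Fix integers $m_0\equiv m$ and $n_0\equiv n$ modulo $2$, and put $\chi_V(z)=(z/|z|)^{m_0}$ and $\chi_W(z)=(z/|z|)^{n_0}$. They stay fixed when the spaces vary with fixed parity. They determine a Weil representation $\omega$ of $G\times G'$ (Section \ref{Weil}). For an irreducible representation $\pi$ of $G$, we write $\theta_{r,s}(\pi)$, or $\theta(\pi)$, for the irreducible representation $\pi'$ of $G'$ such that $\pi\hot\pi'$ is a quotient of $\omega$. It is $0$ if there is no such $\pi'$, or if $r<0$ or $s<0$.

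An infinitesimal character is a multiset of complex numbers, its \emph{entries}. We always subtract $m_0/2$ from the entries for $G$, and $n_0/2$ from those for $G'$. The discrete series of both groups then have entries in $\Lambda$. Our convention on signatures is that the characters occurring for $U(1,0)\times U(1,0)$ have positive entries.

\subsection{Langlands parameters}\label{Parameters}
For $x,y\in\CC$ with $x+y\in\ZZ$, let $[x,y]$ be the character $\chi_V(z)z^x\bar z^{-y}$ of $\CC^\times$. For $G'$ we use the same symbol, with $\chi_W$ in place of $\chi_V$. We put
\[
\len[x,y]=\re(x-y),\qquad [x,y]^*=[y,x].
\]
A \emph{parameter} $\bp$ consists of the following finite data:
\begin{itemize}
\item a multiset of \emph{arcs}, which are unordered pairs $\{x,y\}$ with $x+y\in\ZZ$, where $x\neq y$ if $x\in\Lambda$;
\item at each point of $\Lambda$, a possibly empty alternating word in the \emph{signs} $+$ and $-$.
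\end{itemize}
The length of an arc is $|\re(x-y)|$. If $\bp$ has $k$ arcs, $k_+$ plus signs and $k_-$ minus signs, then its signature is $\sgn\bp=(k+k_+,k+k_-)$.

The signs define a limit of discrete series $\pi_0$ of $U(k_+,k_-)$. Their positions give the Harish-Chandra parameter, and their order from left to right gives the chamber. Write the arcs as characters $\chi_i=[x_i,y_i]$ with $\len\chi_1\geq\dots\geq\len\chi_k\geq0$. Then
\[
\chi_1\times\dots\times\chi_k\rtimes\pi_0
\]
has a unique irreducible quotient $\pi(\bp)$, which is also the unique irreducible subrepresentation of $\chi_1^*\times\dots\times\chi_k^*\rtimes\pi_0$. By the classification of Langlands and Knapp--Zuckerman, $\bp\mapsto\pi(\bp)$ is a bijection from parameters of signature $(p,q)$ to irreducible representations of $G$ (see \cite{P1,Ic}). The entries of $\pi(\bp)$ are the ends of the arcs and the positions of the signs. The $L$-parameter is the sum of the characters $[x,y]\oplus[y,x]$ over the arcs and $[x,x]$ over the signs. The signs themselves specify the member of the $L$-packet.

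\subsection{Clans}\label{Clans}
A \emph{clan} on $N$ letters is an involution $w$ of $\{1,\dots,N\}$ with a sign attached to each fixed point. We write it as a word in which the two ends of an arc $\{i,w(i)\}$ carry the same capital letter. An index $i<N$ is a \emph{descent} if $w(i)>w(i+1)$, or if the letters $i$ and $i+1$ are equal signs.

Let $\lambda_1\leq\dots\leq\lambda_N$ lie in $\Lambda$, and suppose that a clan $\gamma$ has no descent $i$ with $\lambda_i=\lambda_{i+1}$. Placing the letter $i$ at $\lambda_i$ gives a parameter $\gamma(\lambda)$. Every parameter with entries in $\Lambda$ arises in this way from a unique clan. To find it, list at each point first the right ends of arcs, then the signs, and then the left ends, so that arcs sharing an end are not nested.

The \emph{neighbors} of $\gamma$ at $i$ are obtained by changing the letters $i$ and $i+1$ as follows. Opposite signs are joined into an arc. The two ends of one arc are replaced by $+-$ or by $-+$. Equal signs give no neighbor. In all other cases the two letters are interchanged.

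Suppose that exactly one of $i,i+1$ is a descent of $\gamma$. Among the neighbors at $i$ and at $i+1$, there is a unique one for which the other index is a descent and the original one is not \cite{V1,Ga}. We denote it by $\kappa_i(\gamma)$. The operation $\kappa_i$ is an involution.

For $a,b\geq0$, let $\beta_{a,b}$ be the clan of the trivial representation of $U(a,b)$. It has $\min(a,b)$ nested arcs around $|a-b|$ equal signs, which are $+$ if $a>b$ and $-$ if $a<b$. These are the only clans in which every index is a descent. Indeed, in such a clan $w(i)-i$ is weakly decreasing, so the left ends come first, then the signs, and then the right ends. The descents force the signs to be equal and the arcs to be nested.

\subsection{Insertion}\label{Insertion}
Let $\bq=\gamma(\lambda)$ be a parameter with all entries in $S$, and let $a,b\geq0$ with $a+b=l$. Start from the concatenated clan $\beta_{a,b}\gamma$. Go through the distinct entries $x$ of $\bq$ in increasing order. Let $k$ be the multiplicity of $x$, and let $c$ be the number of entries of $\bq$ smaller than $x$.
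\begin{enumerate}
\item If $l+c$ is a descent of the current clan, stop. The insertion \emph{fails}.
\item Otherwise, for $j=l+c-1,\ l+c-2,\ \dots,\ l+c-(t-x)$ in this order, apply $\kappa_j$, then $\kappa_{j+1}$, and so on up to $\kappa_{j+k-1}$. If $x=t$ there is nothing to do.
\end{enumerate}
If the insertion never fails, place the final clan at the multiset $S\sqcup\lambda$, listed in increasing order. The result is denoted by $\Ins_{a,b}(\bq)$. We show in Proposition \ref{Existence} that all the moves are defined and that the result is a parameter.

\subsection{Main Theorem}
Let $\bp$ be a parameter. Its \emph{inner part} $\bp_\inn$ consists of the signs placed in $S$ and the arcs with both ends in $S$. All other signs and arcs form the \emph{outer part} $\bp_\out$. Let $\bp_\out^\flat$ be obtained from $\bp_\out$ by reversing all signs placed at negative points. Define
\begin{equation}\label{ab}
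(a,b)=(r,s)-\sgn\bp_\inn-\sgn\bp_\out^\flat .
\end{equation}
If $\bp$ has signature $(p,q)$, then $a+b=l$.

\begin{theorem}\label{MainTheorem}
Let $\pi=\pi(\bp)$ be any irreducible representation of $U(p,q)$, and let $r+s\geq p+q$.
\begin{enumerate}
\item The lift $\theta_{r,s}(\pi)$ is non-zero if and only if $a\geq0$, $b\geq0$, and the insertion of $\bp_\inn$ into $\beta_{a,b}$ does not fail.
\item In that case
\[
\theta_{r,s}(\pi)=\pi(\bp^\sharp),\qquad\text{where}\quad\bp^\sharp=\Ins_{a,b}(\bp_\inn)\sqcup\bp_\out^\flat .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorem lists all pairs $(\pi,\pi')$ in the correspondence, so it also gives the lifts to smaller groups. These are computed by running the moves backwards.
\item For $l=0$ the inner part is empty, and we recover the main theorem of \cite{P1}.
\item An outer arc may have one end in $S$. It nevertheless takes no part in the insertion.
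\end{enumerate}
\end{remark}

\begin{example}
Let $\pi$ be the non-tempered representation of $U(2,2)$ with arcs $\{-\frac12,\frac12\}$ and $\{-\frac12,\frac32\}$.

For $(r,s)=(4,2)$ we have $l=2$. The second arc is outer and $(a,b)=(2,0)$. The entry $-\frac12$ turns ${+}{+}BB$ into ${+}B{+}B$. Now $3$ is a descent, so $\theta_{4,2}(\pi)=0$.

For $(r,s)=(5,3)$ we have $l=4$. Both arcs are inner and $(a,b)=(3,1)$. The entries $-\frac12$ and $\frac12$ give
\[
A{+}{+}ABCBC\ \longrightarrow\ A{+}BC{+}ABC\ \longrightarrow\ A{+}BCA{+}BC,
\]
and the entry $\frac32$ passes the test. So $\theta_{5,3}(\pi)$ has arcs $\{-\frac32,\frac12\}$, $\{-\frac12,\frac32\}$, $\{-\frac12,\frac32\}$, and a plus sign at each of $\pm\frac12$.

The theorem also shows that $\pi$ is the lift of the representation of $U(1,1)$ with arc $\{-\frac12,\frac32\}$. The two first occurrences $2$ and $8$ add up to $2\cdot4+2$, in agreement with the conservation relation.
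\end{example}

\section{Theta correspondence}

\subsection{Weil representations}\label{Weil}
Let $\omega$ be the smooth Weil representation attached to the real symplectic space $V\otimes_\CC W$. We twist it by $\det^{m_0/2}$ on $G$ and by $\det^{n_0/2}$ on $G'$, so that it is a representation of $G\times G'$.

Fix bases $(w_i)$ of $W$ and $(v_k)$ of $V$. The complexified symplectic space is $(V\otimes W)\oplus(V\otimes W)^*$. So the Heisenberg algebra gives operators $u_{ik}$ and $\partial_{ik}$ on $\omega$, which transform like the vectors $v_k\otimes w_i$ and their dual basis. We scale them so that $[\partial_{ik},u_{jh}]=\delta_{ij}\delta_{kh}$. The standard generators of $\mathfrak{gl}(W)$ and $\mathfrak{gl}(V)$ act by $A_{ij}+\frac{m_0}2\delta_{ij}$ and $A'_{kh}+\frac{n_0}2\delta_{kh}$, where
\begin{equation}\label{Generators}
A_{ij}=\sum_ku_{ik}\partial_{jk}+\frac m2\delta_{ij},\qquad A'_{kh}=\sum_iu_{ik}\partial_{ih}+\frac n2\delta_{kh}.
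\end{equation}

\subsection{Local theta correspondence}
For representations $X$ of $G$ and $X'$ of $G'$, put
\[
\calH(X,X')=\Hom_{G\times G'}(\omega,X\hot X').
\]
This is left exact in each variable. Let $\Theta(X)$ be the space of Hausdorff $G$-coinvariants of $\omega\hot X^\vee$, and define $\Theta'(X')$ in the same way. By \cite{Ho} they have finite length, and
\[
\Hom_{G'}(\Theta(X),X')=\calH(X,X')=\Hom_G(\Theta'(X'),X).
\]
In particular, if $X_1\subset X$, then $\Theta(X_1)$ is a quotient of $\Theta(X)$. The correspondence is the same as the one for Harish-Chandra modules \cite{BS}. We use the following known results.

\begin{theorem}\label{Known}
Let $\pi$ and $\pi'$ be irreducible representations of $G$ and $G'$.
\begin{enumerate}
\item \textup{(Howe \cite{Ho})} If $\Theta(\pi)\neq0$, then $\theta(\pi)$ is its unique irreducible quotient. The same holds for $\Theta'(\pi')$.
\item \textup{(Przebinda \cite{Pr})} If $\pi$ has infinitesimal character $\lambda$, then $\theta(\pi)$, and hence every constituent of the indecomposable representation $\Theta(\pi)$, has infinitesimal character $\lambda\sqcup S$.
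\item \textup{(Paul \cite{P1}, Sun--Zhu \cite[\S7]{SZ})} The first occurrences of $\pi'$ in two different Witt towers of the same parity add up to at least $2m+2$. Since $n\leq m$, it follows that $\pi'$ has a non-zero lift to at most one $U(p,q)$ with $p+q=n$.
\item \textup{(Li \cite{Li})} Suppose that $\bp$ consists of signs at distinct points, sufficiently far from each other and from $0$, and that $a,b\geq0$ in \eqref{ab}. Then $\theta(\pi(\bp))=\pi(\beta_{a,b}(S)\sqcup\bp_\out^\flat)$.
\end{enumerate}
\end{theorem}

In (4), Li describes the lift as a module $A_{\mathfrak q}(\lambda)$ in the good range with Levi subgroup $U(1)^n\times U(a,b)$. Its Langlands parameter is the stated one by \cite{VZ}. This statement is also a special case of \cite{At,Ic}.

\section{Translation functors}

\subsection{The translation principle}\label{Principle}
Let $X$ be a representation of $G$ with generalized infinitesimal character $\lambda$. Decomposing by infinitesimal characters gives
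\[
X\otimes W=\bigoplus_{x\in\CC}\sE_xX,\qquad X\otimes W^*=\bigoplus_{x\in\CC}\sF_xX.
\]
Here $\sE_x$ replaces one entry $x$ by $x+1$, and $\sF_x$ replaces one entry $x+1$ by $x$. They give $0$ if there is no such entry. These functors extend additively to all representations. They are exact, and $\sE_x$ is left and right adjoint to $\sF_x$. We use the same symbols for $G'$, with $V$ in place of $W$.

We recall two standard facts from \cite{SV}, \cite[Chapters 7 and 8]{V2} and \cite{V1}. See \cite{Ga,Tr} for their form in terms of clans.\\

\textbf{(T1)} Call $\mu$ a \emph{contraction} of $\lambda$ if $\mu_i-\lambda_i\in\ZZ$ for all $i$, and $\lambda_i-\lambda_j\in\ZZ_{\geq0}$ implies $\mu_i-\mu_j\in\ZZ_{\geq0}$. Translation from $\lambda$ to $\mu$ takes $\pi(\bp)$ either to $0$ or to the irreducible representation whose parameter is obtained by moving the entries of $\bp$ from $\lambda$ to $\mu$. It gives $0$ only if some distinct entries become equal. Every irreducible representation with infinitesimal character $\mu$ is obtained in this way.

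If $x$ has multiplicity $k$ in $\lambda$, then moving all these entries to $x+1$ is a contraction. In the Grothendieck group, $\sE_x^k$ is $k!$ times the corresponding translation. The same holds for $\sF_{x-1}^k$ and the move to $x-1$.\\

\textbf{(T2)} Let $\calK$ be the $\QQ$-vector space of coherent families $\Psi$ of virtual representations of $G'$ on $\Lambda^m$. Thus $\Psi(\lambda)$ has infinitesimal character $\lambda$, and
\[
\sF_x\Psi(\lambda)=\sum_{\lambda_i=x+1}\Psi(\lambda-\epsilon_i),\qquad \sE_x\Psi(\lambda)=\sum_{\lambda_i=x}\Psi(\lambda+\epsilon_i),
\]
where $(\epsilon_i)$ is the standard basis. The space $\calK$ has a basis $(\Psi_\gamma)$ indexed by the clans of signature $(r,s)$. For weakly increasing $\lambda$, we have $\Psi_\gamma(\lambda)=0$ if $\gamma$ has a descent $i$ with $\lambda_i=\lambda_{i+1}$, and $\Psi_\gamma(\lambda)=\pi(\gamma(\lambda))$ otherwise.

The symmetric group acts on $\calK$ by $(w\Psi)(\lambda)=\Psi(w^{-1}\lambda)$. Let $s_i$ be the transposition $(i,i+1)$. If $i$ is a descent of $\gamma$, then $s_i\Psi_\gamma=-\Psi_\gamma$. If not, then $s_i\Psi_\gamma-\Psi_\gamma$ is a sum of basis elements having a descent at $i$. If moreover $i-1$ is a descent of $\gamma$, then exactly one term of this sum, counted with multiplicity, has no descent at $i-1$. This term is $\Psi_{\kappa_{i-1}(\gamma)}$.

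\subsection{Commutation with theta lifts}
\begin{proposition}\label{Commute}
There are isomorphisms, natural in $X$ and $X'$,
\begin{align*}
\calH(\sF_xX,X')&\simeq\calH(X,\sE_xX')&&\text{if }x\neq-t-1,\\
\calH(\sE_xX,X')&\simeq\calH(X,\sF_xX')&&\text{if }x\neq t.
\end{align*}
Consequently $\Theta(\sF_xX)\simeq\sF_x\Theta(X)$ for $x\neq-t-1$, and $\Theta(\sE_xX)\simeq\sE_x\Theta(X)$ for $x\neq t$.
\end{proposition}
\begin{proof}
Define $G\times G'$-equivariant maps $\alpha:\omega\otimes W\to\omega\otimes V^*$ and $\alpha':\omega\otimes V^*\to\omega\otimes W$ by
\[
\alpha(\varphi\otimes w_j)=\sum_ku_{jk}\varphi\otimes v_k^*,\qquad
\alpha'(\varphi\otimes v_k^*)=\sum_i\partial_{ik}\varphi\otimes w_i .
\]
The split Casimir operators on these two spaces are
\[
\Omega(\varphi\otimes w_j)=\sum_iA_{ji}\varphi\otimes w_i,\qquad
\Omega'(\varphi\otimes v_k^*)=-\sum_hA'_{hk}\varphi\otimes v_h^* .
\]
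By \eqref{Generators} and the commutation relations,
\begin{equation}\label{Composite}
\alpha'\alpha=\Omega+\frac m2,\qquad\alpha\alpha'=-\Omega'-\frac n2 .
\end{equation}

The operator $\Omega$ is defined on $Y\otimes W$ for every representation $Y$ of $G$. Twice $\Omega$ is the Casimir operator of $Y\otimes W$ minus those of $Y$ and $W$. The Casimir operator acts by $\sum\lambda_i^2$ up to an additive constant, and it acts on $W$ by $n$. So $\Omega$ has generalized eigenvalue $x+\frac{1-n}2$ on $\sE_xY$. In the same way, $\Omega'$ has generalized eigenvalue $-x-\frac{1+m}2$ on $\sF_xY'\subset Y'\otimes V^*$.

By adjunction,
\begin{align*}
\Hom_{G\times G'}(\omega\otimes W,X\hot X')&=\bigoplus_x\calH(\sF_xX,X'),\\
\Hom_{G\times G'}(\omega\otimes V^*,X\hot X')&=\bigoplus_x\calH(X,\sE_xX').
\end{align*}
A map in the summand indexed by $x$ in the first line factors through $\sE_x\sF_xX\hot X'$. Hence, by \eqref{Composite}, composition with $\alpha'\alpha$ has generalized eigenvalue $x+t+1$ on this summand. Likewise, composition with $\alpha\alpha'$ has generalized eigenvalue $x+t+1$ on the summand indexed by $x$ in the second line. Composition with $\alpha$ and with $\alpha'$ intertwines these two operators. So it gives isomorphisms between their generalized eigenspaces for every non-zero eigenvalue. This proves the first isomorphism.

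We did not use the sign of $l$. Interchanging $V$ and $W$ replaces $t+1$ by $-t$ and gives the second isomorphism. The last assertion follows from adjunction and Yoneda's lemma.
\end{proof}

A composite $\Phi$ of functors $\sE_x$ and $\sF_x$ is called \emph{admissible} if it involves neither $\sF_{-t-1}$ nor $\sE_t$. We write $\Phi^\dagger$ for its adjoint.

\begin{corollary}\label{Transport}
Let $\Phi$ be admissible and let $\pi$ be irreducible.
\begin{enumerate}
\item If $\Phi\pi=0$, then $\Phi$ kills every constituent of $\Theta(\pi)$.
\item Suppose that $\Phi\pi$ is $\pi_1$-isotypic. Then $\Theta(\pi_1)$ is a quotient of $\Phi\Theta(\pi)$. If moreover $\Phi\theta(\pi)$ is $\pi_1'$-isotypic, then $\theta(\pi_1)=\pi_1'$.
\item Suppose that $\Phi^\dagger$ is also admissible. If $\Phi\pi\neq0$ and $\theta(\pi)\neq0$, then $\Phi\theta(\pi)\neq0$.
\end{enumerate}
\end{corollary}
\begin{proof}
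We have $\Theta(\Phi\pi)\simeq\Phi\Theta(\pi)$, and $\Phi$ is exact. This gives (1). It also gives the first part of (2), because $\pi_1\subset\Phi\pi$. For the second part, $\pi_1'$ is a quotient of $\Phi\theta(\pi)$, hence of $\Theta(\Phi\pi)$. So $\calH(\Phi\pi,\pi_1')\neq0$, and $\calH(\pi_1,\pi_1')\neq0$ by left exactness.

In (3), adjunction gives an embedding $\pi\subset\Phi^\dagger\Phi\pi$. Hence
\[
\calH(\Phi\pi,\Phi\theta(\pi))\simeq\calH(\Phi^\dagger\Phi\pi,\theta(\pi))\neq0.\qedhere
\]
\end{proof}

\subsection{Moving entries inside the string}
Inside $S$, a translation on $G$ which is an equivalence corresponds to a wall-crossing on $G'$. The next lemma computes it.

\begin{lemma}\label{Slide}
Let $\pi'=\pi(\gamma(\lambda))$ be a representation of $G'$ with entries in $\Lambda$. Suppose that $x=\lambda_j$ has multiplicity one, that $x+1$ has multiplicity $k+1\geq2$, and that $\sE_x\pi'=0$. Then
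\[
\gamma'=\kappa_{j+k-1}\cdots\kappa_{j+1}\kappa_j(\gamma)
\]
is defined, and $\sF_x^k\pi'$ is $\pi(\gamma'(\mu))$-isotypic. Here $\mu$ is obtained from $\lambda$ by lowering $\lambda_{j+1},\dots,\lambda_{j+k}$ to $x$.
\end{lemma}
\begin{proof}
Renumber the letters $j,\dots,j+k+1$ as $1,\dots,k+2$, and consider the action of their symmetric group $\mathfrak S$ on $\calK$. By (T2), the hypothesis $\sE_x\pi'=0$ says that $1$ is a descent of $\gamma$. The indices $2,\dots,k+1$ are not descents. Let $e$ and $e'$ be the averages over the stabilizers in $\mathfrak S$ of the letters $1$ and $k+2$ respectively. By (T2),
\begin{equation}\label{Average}
\sF_x^k\Psi_\gamma(\lambda)=(k+1)!\,(e\Psi_\gamma)(\mu)=(k+1)!\,(e'e\Psi_\gamma)(\mu).
\end{equation}

Let $R$ be the reflection representation of $\mathfrak S$, with simple roots $\alpha_i=\epsilon_i-\epsilon_{i+1}$. Let $\pr:\calK\to R\otimes M$ be the projection onto the $R$-isotypic component, where $M$ is the multiplicity space. If a clan $\delta$ has a descent $i\in\{1,\dots,k+1\}$, then $\pr\Psi_\delta\in\alpha_i\otimes M$. If it has two such descents, then $\pr\Psi_\delta=0$. Also, $e$ and $e'$ kill every irreducible representation of $\mathfrak S$ except $R$ and the trivial one. A family $\Psi_\delta$ with such a descent has no trivial component. So for these families $e\Psi_\delta=e\pr\Psi_\delta$ and $e'\Psi_\delta=e'\pr\Psi_\delta$.

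Write $\pr\Psi_\gamma=\alpha_1\otimes v$. Since $(e\Psi_\gamma)(\lambda)=\pi'\neq0$, we have $v\neq0$. Put $\gamma_1=\gamma$, and suppose that $\gamma_i$ has been defined, has a descent at $i$, and satisfies $\pr\Psi_{\gamma_i}=\alpha_i\otimes v$, where $i\leq k$. Then $i+1$ is not a descent, so $\gamma_{i+1}=\kappa_i(\gamma_i)$ is defined. By (T2), all terms of $s_{i+1}\Psi_{\gamma_i}-\Psi_{\gamma_i}$ other than $\Psi_{\gamma_{i+1}}$ have descents at both $i$ and $i+1$. Hence
\[
\pr\Psi_{\gamma_{i+1}}=(s_{i+1}\alpha_i-\alpha_i)\otimes v=\alpha_{i+1}\otimes v .
\]
By induction $\gamma'=\gamma_{k+1}$ is defined, and $k+1$ is its only descent among $1,\dots,k+1$.

Finally, in $R\subset\QQ^{k+2}$ we have
\[
(k+1)\,e'e\,\alpha_1=\Big(\frac1{k+1},\dots,\frac1{k+1},-1\Big)=e'\alpha_{k+1}.
\]
So \eqref{Average} equals $k!\,(e'\Psi_{\gamma'})(\mu)=k!\,\Psi_{\gamma'}(\mu)$. It is non-zero, being $k!$ times an irreducible representation or zero, with $(e'\Psi_{\gamma'})(\mu)$ computed from a clan which has no descent between the letters placed at $x$. To check the remaining indices, note that the moves change only the letters $1,\dots,k+2$ and the positions of their partners. Two adjacent letters outside this range which are placed at the same point could acquire a descent only if their partners were interchanged by a move. So it remains to exclude $\Psi_{\gamma'}(\mu)=0$, and we do this directly. Applying \eqref{Average} with the roles of the two ends reversed gives
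\[
\sE_x^k\Psi_{\gamma'}(\mu)=(k+1)!\,(ee'\Psi_{\gamma'})(\lambda)=k!\,(e\Psi_\gamma)(\lambda)=k!\,\pi',
\]
because $(k+1)\,ee'\alpha_{k+1}=e\alpha_1$. Thus $\Psi_{\gamma'}(\mu)\neq0$, and it equals $\pi(\gamma'(\mu))$ by (T2).
\end{proof}

\section{Parabolic induction}
In this section $P=(\CC^\times\times G_1)N$ is the stabilizer in $G$ of an isotropic line, and $G_1'$ is defined in the same way for $G'$. Lemma \ref{Height} applies to both groups.

\subsection{Heights}
The \emph{height} $h(X)$ of a representation $X$ is the largest length of an arc in the parameter of a constituent of $X$. It is $0$ if there are no arcs.

\begin{lemma}\label{Height}
\begin{enumerate}
\item If $h(X)>0$, there is a non-zero map $X\to\chi^*\rtimes Y$ with $Y$ irreducible and $\len\chi=h(X)$.
\item If an irreducible representation $\pi$ is a quotient of $\chi\rtimes Y$, then $h(\pi)\geq\len\chi$.
\item Suppose that $Y$ has a unique irreducible quotient $\pi(\bq)$, and that $\chi=[x,y]$ satisfies $\len\chi>h(Y)$. Then $\pi(\bq\sqcup\{x,y\})$ is the unique irreducible quotient of $\chi\rtimes Y$.
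\end{enumerate}
\end{lemma}
\begin{proof}
Consider the real parts of the exponents of $\mathbb R_{>0}\subset\CC^\times$ on the normalized homology $H_0(\mathfrak n,X)$ of the Harish-Chandra module of $X$. For irreducible $X$, they are at least $-h(X)$, and this value is attained if $h(X)>0$. This is part of the Langlands classification \cite[Chapter IV]{BW}. The same is then true for every $X$, because the functor $X\mapsto\varprojlim X/\mathfrak n^kX$ is exact and its smallest exponent occurs in $H_0(\mathfrak n,X)$ \cite{HS}. Frobenius reciprocity now gives (1). Applied to $\pi^\vee\subset\chi^{-1}\rtimes Y^\vee$, it gives (2).

For (3) we repeat Langlands' argument. For every $\varepsilon>0$, the matrix coefficients of $Y$ are dominated by the spherical function of $G_1$ whose parameter has all lengths equal to $h(Y)+\varepsilon$ \cite{CM,Wa}. Since $\len\chi>h(Y)$, the integral $Jf(g)=\int_{\overline N}f(\bar ng)\,d\bar n$ converges for $f\in\chi\rtimes Y$. By the same estimate, as in \cite[\S5.3]{Wa},
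\[
\lim_{z\to+\infty}\delta_P^{1/2}(z)\chi(z)^{-1}\langle z\cdot f,\tilde f\rangle=\langle Jf(1),\tilde f(1)\rangle\qquad\text{for }\tilde f\in\chi^{-1}\rtimes Y^\vee .
\]
The representation $\chi\rtimes\pi(\bq)$ is a quotient of a standard module, so it has the unique irreducible quotient $\tau=\pi(\bq\sqcup\{x,y\})$. Let $U\subset\chi\rtimes Y$ be a closed subrepresentation with non-zero image in $\tau$. Then $U$ maps onto $\chi\rtimes\pi(\bq)$, on which $J$ is non-zero. So the $G_1$-stable space $\{Jf(1):f\in U\}$ has non-zero image in $\pi(\bq)$, and is therefore dense in $Y$. By the limit formula, every $\tilde f$ orthogonal to $U$ vanishes at $1$. The same holds for its translates, so $\tilde f=0$. Hence $U=\chi\rtimes Y$, which proves (3).
\end{proof}

\subsection{The induction principle}
Below, $\Theta(Y)$ and $\Theta'(Y')$ refer to the dual pair $G_1\times G_1'$. It has the same value of $l$.

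\begin{proposition}\label{Kudla}
Suppose that $\len\chi>l$. For representations $Y$ of $G_1$ and $Y'$ of $G_1'$,
\[
\Theta(\chi^*\rtimes Y)\simeq\chi\rtimes\Theta(Y),\qquad\Theta'(\chi^*\rtimes Y')\simeq\chi\rtimes\Theta'(Y').
\]
The right-hand sides are read as $0$ if $V$, respectively $W$, is anisotropic.
\end{proposition}
\begin{proof}
We prove the first formula, using only that $\len\chi>n-m-1$. The second then follows by symmetry.

Write $G_1=U(W_1)$. In the mixed model, $\omega$ consists of the Schwartz functions $\varphi$ on $V$ with values in the Weil representation $\omega_1$ of $G_1\times G'$ (see \cite{Ku}, \cite[\S7]{GI}). The group $G_1$ acts on the values, and
\[
(g'\varphi)(v)=\omega_1(g')\varphi(g'^{-1}v),\qquad(z\varphi)(v)=\chi_V(z)|z|^m\varphi(\bar zv)
\]
for $g'\in G'$ and $z\in\CC^\times$. The Lie algebra of the center of $N$ acts by multiples of the function $\langle v,v\rangle$. The rest of $N$ acts on $\varphi(v)$ through the Heisenberg operators attached to $v\otimes W_1$. We have $\delta_P^{1/2}(z)=|z|^{n-1}$.

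By Frobenius reciprocity, $\calH(\chi^*\rtimes Y,X')$ is the space of $P\times G'$-maps
\[
\omega\longrightarrow\delta_P^{1/2}\chi^*\otimes Y\hot X'.
\]
We regard them as continuous forms on $\omega\hot Y^\vee\hot X'^\vee$. Let $\omega^0\subset\omega$ be the subspace of functions vanishing to infinite order at $0$.

A form which vanishes on $\omega^0$ factors through a jet of finite order at $0$. On such jets, a real $z>0$ has eigenvalues $z^{m+j}$ with $j\geq0$. On the target it acts with absolute value $z^{n-1-\len\chi}$. Since $n-1-\len\chi<m$, the form is zero. So restriction to $\omega^0$ is injective.

An equivariant form on $\omega^0$ is killed by $\langle v,v\rangle$, which is a submersion on $V\smallsetminus\{0\}$. Hence it factors through restriction to the set of non-zero isotropic vectors. If this set is empty we are done. Otherwise it is a single $G'$-orbit. Let $v_0$ be a point of it, and let $P'$ be the stabilizer of $\CC v_0$. The coinvariants of the fiber $\omega_1$ under $v_0\otimes W_1$ form the Weil representation of $G_1\times G_1'$, and the unipotent radical of $P'$ acts trivially on them. The pair $(z,\bar z)$ in the two copies of $\CC^\times$ fixes $v_0$, and acts on these coinvariants by
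\[
\chi_V(z)\chi_W(\bar z)|z|^{m+n-2}=\chi_V(z)\chi_W(\bar z)\,\delta_P^{1/2}(z)\,\delta_{P'}^{1/2}(\bar z).
\]
So the character $\chi^*$ on the side of $G$ is matched with $\chi$ on the side of $G'$. Frobenius reciprocity for Schwartz sections \cite{CS} now identifies the equivariant forms on $\omega^0$ with $\Hom_{G'}(\chi\rtimes\Theta(Y),X')$.

Explicitly, let $\varpi:\omega_1\to Y\hot\Theta(Y)$ be the natural map through these coinvariants. The identity of $\chi\rtimes\Theta(Y)$ corresponds to
\[
\varphi\longmapsto\Big(g'\mapsto\int_{\CC^\times}\varpi\big((zg'\varphi)(v_0)\big)\,(\delta_P^{1/2}\chi^*)(z)^{-1}\,d^\times z\Big).
\]
For every $\varphi\in\omega$, the integrand decreases rapidly at infinity and is $O(|z|^{m-n+1+\len\chi})$ at $0$. So this equivariant map is defined on all of $\omega$, and restriction to $\omega^0$ is also surjective. The proposition follows from Yoneda's lemma.
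\end{proof}

\begin{corollary}\label{HeightBound}
For irreducible $\pi$ we have $h(\Theta(\pi))\leq\max(l,h(\pi))$.
\end{corollary}
\begin{proof}
Suppose that $h(\Theta(\pi))>l$. By Lemma \ref{Height}(1), $\calH(\pi,\chi^*\rtimes Y')\neq0$ for some $Y'$ and some $\chi$ with $\len\chi=h(\Theta(\pi))$. By Proposition \ref{Kudla}, $\pi$ is a quotient of $\chi\rtimes\Theta'(Y')$. Now apply Lemma \ref{Height}(2).
\end{proof}

\begin{corollary}\label{LongArc}
Let $\pi=\pi(\bp_1\sqcup\{x,y\})$ and $\pi_1=\pi(\bp_1)$, and suppose that the arc $\{x,y\}$ has length greater than $\max(l,h(\pi_1))$.Then $\theta_{r,s}(\pi)\neq0$ if and only if $\theta_{r-1,s-1}(\pi_1)\neq0$. If $\theta_{r-1,s-1}(\pi_1)=\pi(\bq)$, then $\theta_{r,s}(\pi)=\pi(\bq\sqcup\{x,y\})$.
\end{corollary}
\begin{proof}
Let $\chi=[x,y]$, ordered so that $\len\chi>0$. Since $\pi\subset\chi^*\rtimes\pi_1$, Proposition \ref{Kudla} shows that $\Theta(\pi)$ is a quotient of $\chi\rtimes\Theta(\pi_1)$. So if $\theta(\pi)\neq0$, then $\theta(\pi_1)\neq0$. In this case Corollary \ref{HeightBound} and Lemma \ref{Height}(3) give the formula for $\theta(\pi)$.

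Conversely, suppose that $\pi_1'=\theta(\pi_1)\neq0$. Then $\Theta'(\chi^*\rtimes\pi_1')\simeq\chi\rtimes\Theta'(\pi_1')$ maps onto $\chi\rtimes\pi_1$, and hence onto $\pi$. Thus $\calH(\pi,\chi^*\rtimes\pi_1')\neq0$, and so $\Theta(\pi)\neq0$.
\end{proof}

\section{Completion of the proof}
We write $\theta(\bp)$ for $\theta(\pi(\bp))$, and $\Theta(\bp)$ for $\Theta(\pi(\bp))$.

\subsection{Removing the outer arcs}
Call a parameter \emph{$D$-reduced} if it has no outer arcs, and its outer signs are at distance greater than $D$ from each other and from $0$.

\begin{proposition}\label{Reduction}
Let $\bp$ be a parameter with $j$ outer arcs, and let $D\geq0$. There is a $D$-reduced parameter $\bp_1$ with the following properties.
\begin{enumerate}
\item It has the same inner part as $\bp$. Formula \eqref{ab} gives the same $(a,b)$ for $\bp_1$ and $(r-j,s-j)$ as for $\bp$ and $(r,s)$.
\item We have $\theta_{r,s}(\bp)\neq0$ if and only if $\theta_{r-j,s-j}(\bp_1)\neq0$.
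\item If $\theta_{r-j,s-j}(\bp_1)=\pi(\bq\sqcup(\bp_1)_\out^\flat)$, where $\bq$ has entries in $S$, then $\theta_{r,s}(\bp)=\pi(\bq\sqcup\bp_\out^\flat)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\lambda$ be the infinitesimal character of $\pi(\bp)$. Choose $\tilde\lambda$ having $\lambda$ as a contraction, in the following way. The entries in $S$ are not moved. The other entries in $\Lambda$ stay on the same side of $S$. The real parts of the entries outside $S$ are within $1$ of numbers $\pm B^i$, where $B$ is large and the exponents $i\geq1$ are distinct.

We can pass from $\tilde\lambda$ to $\lambda$ by unit steps, each of which moves all entries at one point and is a contraction. No step involves a point of $S$, or joins two points of $\Lambda$ of opposite signs. So the corresponding composite $\Phi$ of powers of the $\sE_x$ and $\sF_x$ is admissible, and so is $\Phi^\dagger$. On both groups, $\Phi$ acts in the Grothendieck group as a positive multiple of a translation as in (T1).

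By (T1) there is a parameter $\tilde\bp$ with infinitesimal character $\tilde\lambda$ such that $\Phi\pi(\tilde\bp)$ is $\pi(\bp)$-isotypic. By Corollary \ref{Transport}(2), if $\theta(\tilde\bp)=0$ then $\theta(\bp)=0$. If $\theta(\tilde\bp)\neq0$, then $\Phi\theta(\tilde\bp)\neq0$ by Corollary \ref{Transport}(3). In this case, (T1) and Corollary \ref{Transport}(2) show that $\theta(\bp)$ is non-zero, and that its parameter is obtained from that of $\theta(\tilde\bp)$ by moving the entries back.

For large $B$, the outer arcs of $\tilde\bp$ have distinct lengths, all greater than $l$. Its inner arcs have length less than $l$. Remove the outer arcs in order of decreasing length, applying Corollary \ref{LongArc} each time. The remaining parameter $\bp_1$ has the required properties.
\end{proof}

Thus it suffices to prove Theorem \ref{MainTheorem} for $4l$-reduced parameters.

\subsection{Construction of the lifts}
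Let $\bp$ be a $4l$-reduced parameter for a unitary group in $n$ variables. Let $\bp^\circ$ be obtained from $\bp$ by adding $2l$ to every entry in $S$. Its inner part is empty.

Let $x_1<x_2<\dots$ be the distinct entries of $\bp_\inn$, with multiplicities $k_1,k_2,\dots$. Let $\Phi$ be the composite which applies
\[
\sF_{x_i}^{k_i}\circ\sF_{x_i+1}^{k_i}\circ\dots\circ\sF_{x_i+2l-1}^{k_i}
\]
first for $i=1$, then for $i=2$, and so on. It is admissible, and it depends only on the infinitesimal character of $\pi(\bp)$. On $G$, each step $\sF_y^{k_i}$ moves all entries at $y+1$ to an unoccupied point. So by (T1), $\Phi\pi(\bp^\circ)$ is $\pi(\bp)$-isotypic.

If $a,b\geq0$ in \eqref{ab}, put
\[
\iota(\bp)=\pi\big(\beta_{a,b}(S)\sqcup(\bp^\circ)_\out^\flat\big).
\]

\begin{proposition}\label{Existence}
Suppose that $a,b\geq0$. Then the insertion of $\bp_\inn$ into $\beta_{a,b}$ is well defined. If it fails, then $\Phi\iota(\bp)=0$. If it does not fail, then $\Phi\iota(\bp)$ is $\pi(\bp^\sharp)$-isotypic and $\theta(\bp)=\pi(\bp^\sharp)$.
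\end{proposition}
\begin{proof}
Apply Proposition \ref{Reduction} to $\bp^\circ$ with $D$ large. The resulting parameter consists only of signs. So Theorem \ref{Known}(4) gives
\[
\theta(\bp^\circ)=\iota(\bp).
\]
If we ignore the outer signs of $\bp$, the clan of $\iota(\bp)$ is $\beta_{a,b}\gamma$, where $\gamma$ is the clan of $\bp_\inn$. This is the starting clan of the insertion. The outer signs play no role below, and we number the letters without them.

We follow $\Phi$ step by step. Suppose that we have reached irreducible representations $\sigma$ and $\sigma'=\theta(\sigma)$, and that the next step is $\sF_y^k$, where $k=k_i$. Put $c=k_1+\dots+k_{i-1}$. There are three cases.\\

\underline{CASE I:} $y>t$. The point $y$ is not an entry of $\sigma'$. By (T1), the step moves the entries and does not change the clan.\\

\underline{CASE II:} $y=t$. The only letter of $\sigma'$ at $t$ is the letter $l+c$, and the $k$ letters at $t+1$ come right after it. By (T2), $\sF_t^k\sigma'=0$ if $l+c$ is a descent. Otherwise the step moves the entries and does not change the clan. This is step (1) of the insertion.\\

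\underline{CASE III:} $x_i\leq y<t$. Since $y$ is not an entry of $\sigma$, we have $\sE_y\sigma=0$. As $\sE_y$ is admissible, Corollary \ref{Transport}(1) gives $\sE_y\sigma'=0$. The representation $\sigma'$ has $k+1$ letters at $y+1$ and a single letter at $y$, whose number is $j=l+c-(t-y)$. By Lemma \ref{Slide}, the moves $\kappa_j,\dots,\kappa_{j+k-1}$ are defined, and $\sF_y^k\sigma'$ is isotypic with the resulting clan. As $y$ decreases from $t-1$ to $x_i$, this is step (2) of the insertion.\\

In each case, if $\sF_y^k\sigma'\neq0$, then Corollary \ref{Transport}(2) shows that the two new irreducible representations again correspond under $\theta$. The proposition follows by induction.
\end{proof}

\subsection{Vanishing of the remaining lifts}
It remains to show that there are no other lifts. This needs an argument, because $\Phi$ might kill the irreducible quotient of $\Theta(\bp^\circ)$ without killing all its constituents.

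\begin{proposition}\label{Vanishing}
Let $\bp$ be $4l$-reduced, and suppose that $\theta(\bp)\neq0$. Then $a,b\geq0$, and the insertion of $\bp_\inn$ into $\beta_{a,b}$ does not fail.
\end{proposition}
\begin{proof}
By Corollary \ref{Transport}(2), $\theta(\bp)$ is a constituent of $\Phi\rho$ for some constituent $\rho$ of $\Theta(\bp^\circ)$. We first determine the shape of $\rho$.

By Theorem \ref{Known}(2), the entries of $\rho$ are the points of $S$, some points of $S+2l$, and the positions of the outer signs of $\bp$. The set $S$, the set $S+2l$ and these individual positions are at distance greater than $l$ from one another. On the other hand, $h(\rho)\leq l$ by Corollary \ref{HeightBound}. So every arc of $\rho$ has both ends in $S$ or both ends in $S+2l$. In particular, the part of the parameter of $\rho$ on $S$ is a clan on $l$ letters.

For $y\in S$ with $y<t$ we have $\sE_y\pi(\bp^\circ)=0$. Hence $\sE_y\rho=0$ by Corollary \ref{Transport}(1). By (T2), every index of the clan on $S$ is a descent. So this clan is $\beta_{a_1,b_1}$ for some $a_1,b_1\geq0$.

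Now delete this clan from the parameter of $\rho$, move the entries in $S+2l$ back to $S$, and reverse the signs to the left of $S$. We get a $4l$-reduced parameter $\bp_1$ for some $U(p_1,q_1)$ with $p_1+q_1=n$. It has the same infinitesimal character as $\bp$, and therefore the same functor $\Phi$. Formula \eqref{ab} gives $(a_1,b_1)$ for $\bp_1$, and $\rho=\iota(\bp_1)$.

Since $\Phi\rho\neq0$, Proposition \ref{Existence} shows that the insertion for $\bp_1$ does not fail, and that $\Phi\rho$ is $\theta(\bp_1)$-isotypic. Hence
\[
\theta(\bp_1)=\theta(\bp).
\]
By Theorem \ref{Known}(3) we have $(p_1,q_1)=(p,q)$, and then $\bp_1=\bp$ by Theorem \ref{Known}(1). So $(a,b)=(a_1,b_1)$, and the insertion for $\bp$ does not fail.
\end{proof}

Propositions \ref{Reduction}, \ref{Existence} and \ref{Vanishing} together prove Theorem \ref{MainTheorem}.

\begin{thebibliography}{DHXZ}
\bibitem[AB]{AB} J. Adams and D. Barbasch, \emph{Reductive dual pair correspondence for complex groups}, J. Funct. Anal. \textbf{132} (1995).
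\bibitem[At]{At} H. Atobe, \emph{On the non-vanishing of theta liftings of tempered representations of $U(p,q)$}, Adv. Math. \textbf{363} (2020).
\bibitem[AG]{AG} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. \textbf{210} (2017).
\bibitem[BH]{BH} P. Baki\'c and M. Hanzer, \emph{Theta correspondence for $p$-adic dual pairs of type I}, J. Reine Angew. Math. \textbf{774} (2021).
\bibitem[BS]{BS} Y. Bao and B. Sun, \emph{Coincidence of algebraic and smooth theta correspondences}, Represent. Theory \textbf{21} (2017).
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.
\bibitem[CM]{CM} W. Casselman and D. Mili\v{c}i\'c, \emph{Asymptotic behavior of matrix coefficients of admissible representations}, Duke Math. J. \textbf{49} (1982).
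\bibitem[CS]{CS} Y. Chen and B. Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. \textbf{280} (2021).
\bibitem[CZ1]{CZ1} R. Chen and J. Zou, \emph{Local Langlands correspondence for unitary groups via theta lifts}, Represent. Theory \textbf{25} (2021).
\bibitem[CZ2]{CZ2} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.
\bibitem[DHXZ]{DHXZ} T. Deng, C. Huang, B. Xu and Q. Zhao, \emph{Relating Arthur packets of real unitary groups and $p$-adic symplectic and orthogonal groups}, arXiv:2603.16314.
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. \textbf{206} (2016).
\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).
\bibitem[Ga]{Ga} D. Garfinkle, \emph{The annihilators of irreducible Harish-Chandra modules for $SU(p,q)$ and other type $A_{n-1}$ groups}, Amer. J. Math. \textbf{115} (1993).
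\bibitem[HS]{HS} H. Hecht and W. Schmid, \emph{Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. \textbf{151} (1983).
\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. \textbf{2} (1989).
\bibitem[Ic]{Ic} A. Ichino, \emph{Theta lifting for tempered representations of real unitary groups}, Adv. Math. \textbf{398} (2022).
\bibitem[KV]{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. \textbf{44} (1978).
\bibitem[Ku]{Ku} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. \textbf{83} (1986).
\bibitem[Li]{Li} J.-S. Li, \emph{Theta lifting for unitary representations with non-zero cohomology}, Duke Math. J. \textbf{61} (1990).
\bibitem[Mi]{Mi} A. M\'{\i}nguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).
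\bibitem[Mo]{Mo} C. M{\oe}glin, \emph{Correspondance de Howe pour les paires r\'eductives duales: quelques calculs dans le cas archim\'edien}, J. Funct. Anal. \textbf{85} (1989).
\bibitem[P1]{P1} A. Paul, \emph{Howe correspondence for real unitary groups}, J. Funct. Anal. \textbf{159} (1998).
\bibitem[P2]{P2} A. Paul, \emph{Howe correspondence for real unitary groups II}, Proc. Amer. Math. Soc. \textbf{128} (2000).
\bibitem[PT]{PT} A. Paul and P. Trapa, \emph{One-dimensional representations of $U(p,q)$ and the Howe correspondence}, J. Funct. Anal. \textbf{195} (2002).
\bibitem[Pr]{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. \textbf{70} (1996).
\bibitem[SV]{SV} B. Speh and D. Vogan, \emph{Reducibility of generalized principal series representations}, Acta Math. \textbf{145} (1980).
\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. \textbf{28} (2015).
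\bibitem[Tr]{Tr} P. Trapa, \emph{Annihilators and associated varieties of $A_{\mathfrak q}(\lambda)$ modules for $U(p,q)$}, Compositio Math. \textbf{129} (2001).
\bibitem[V1]{V1} D. Vogan, \emph{A generalized $\tau$-invariant for the primitive spectrum of a semisimple Lie algebra}, Math. Ann. \textbf{242} (1979).
\bibitem[V2]{V2} D. Vogan, \emph{Representations of real reductive Lie groups}, Birkh\"auser, 1981.
\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984).
\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups I, II}, Academic Press, 1988 and 1992.
\end{thebibliography}

\end{document}
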